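# Fluctuation exponents below one half for Euclidean first-passage percolation in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that passage times in isotropic first-passage percolation on $\mathbb R^d$, $d\ge2$, fluctuate by a power of the distance strictly below $1/2$. There is $\varepsilon>0$ such that $T(0,x)-\mu|x|$ is $O(|x|^{1/2-\varepsilon})$ in every $L^q$. In particular the variance is $O(|x|^{1-2\varepsilon})$, and the wandering exponent of geodesics is strictly below $3/4$. The result covers the Howard–Newman model and Riemannian models with finite range of dependence. To our knowledge, a polynomial improvement of the variance was known only for planar Riemannian models. The proof couples a ratio convergence estimate with a concentration estimate at an intermediate scale, so that each improves the other.

## 1 Introduction

We study the passage time $T_s=T(0,se_1)$ in a random medium whose law is invariant under Euclidean motions. Martingale methods bound its fluctuations by $\sqrt s$. This is the order of a sum of $s$ independent weights, and it ignores that a geodesic is the best of many paths. In dimension $d\ge2$ the true order is expected to be $s^\chi$ with $\chi<1/2$. We prove such a bound in all these dimensions.

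**Fluctuations in first-passage percolation:** On $\mathbb Z^d$, Kesten [16] proved $\operatorname{Var}T_s=O(s)$. Benjamini, Kalai and Schramm [6] obtained $O(s/\log s)$ for two-valued weights, and [5, 11] extended this to general weights. The mean approaches $\mu s$ with an error of order $\sqrt s$ up to logarithms [1]. Under a curvature assumption, the wandering exponent is at most $3/4$ [17]. Gaining a power of $s$ in these bounds is a central open problem of the subject, see [2].

Howard and Newman [14, 15] introduced a model on a Poisson process whose limit shape is a ball, and proved the exponent bounds $1/2$ and $3/4$ for it. Damron and Wang [12] reduced the logarithm in the convergence rate. Bernstein, Damron and Greenwood [7] proved the variance bound $O(s/\log s)$.

The closest work is that of Basu, Sidoravicius and Sly on isotropic models in the plane. In [3] they prove concentration at the scale of the standard deviation. In [4] they obtain $\operatorname{Var}T_s=O(s^{1-\varepsilon})$ for planar Riemannian models, by establishing disorder chaos at many scales. We know of no such bound for $d\ge3$, nor for the Howard–Newman model in any dimension.

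**Ratio convergence at an intermediate scale:** Our starting point is the work of Bungert, Calder and Roith [9] on the graph infinity Laplacian. Following [15], they combine isotropy, concentration and a covering of spheres to show that $\mathbb ET_s/\mathbb ET_{2s}\to1/2$ at a rate. They then use this estimate at an intermediate scale, where it replaces the missing consistency of the microscopic model.

We apply this idea to the passage time itself. Suppose that $Q(n)$ bounds the deviation of $T_n$ from $\mu n$. Then, on boxes of length $n$ and width $\sqrt{nQ(n)}$, the metric is described up to an error $\tau Q(n)$ by a *label* with a bounded number of values. At distance $Mn$ we therefore see a percolation model of bounded complexity. Hypercontractivity for the labels shows that its fluctuations are an arbitrarily small multiple of $\sqrt M\,Q(n)$ when $M$ is large. The ratio argument, carried out without a logarithmic loss, transfers this gain to the mean and closes the loop.

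Several ingredients come from elsewhere. Boxes of this shape, and the plan of gaining a constant factor at every scale, appear in [3, 4]. Hypercontractivity and averaging over shifts are the method of [6, 19], and discretizing the coordinates first goes back to [8]. Improving tails by subdividing a geodesic is in the spirit of [13]. Appendix A is a variant of the greedy lattice animal bound [10].

**Structure of this paper:** Section 2 contains the models and the main theorem. Section 3 turns moment bounds into uniform estimates. Section 4 proves the improved concentration, and Section 5 proves near superadditivity and the theorem. The appendices collect two auxiliary inequalities and verify our assumptions for the two models.

## 2 Setup and main results

### 2.1 Paths and distances

Let $d\ge2$. Let $\omega$ be a Poisson process on $\mathbb R^d$ of unit intensity with i.i.d. marks, or a Gaussian white noise. Let $T$ be a jointly measurable pseudo-metric on $\mathbb R^d$ determined by $\omega$. We work on a complete probability space. There are two main examples.

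* **The Howard–Newman model.** Fix $\alpha>1$. Let $q(x)$ be the Poisson point nearest to $x$, with ties broken by uniform marks. Then $T(x,y)$ is the infimum of $\sum|q_i-q_{i-1}|^\alpha$ over finite sequences of Poisson points from $q(x)$ to $q(y)$.
* **Riemannian models.** Let $\varphi$ be a continuous random field with values in $[a,b]\subset(0,\infty)$ and an isometry invariant law, such that $\varphi(x)$ is determined by $\omega$ on $B(x,1)$. Then $T(x,y)$ is the infimum of $\int_\gamma\varphi\,ds$ over curves from $x$ to $y$.

Events indexed by $N$ hold *with overwhelming probability* (w.o.p.) if their complements have probability $O(N^{-q})$ for every $q$. Given $N$, put $\rho=N^{1/10}$. A *geodesic* from $x$ to $y$ is a sequence $x=u^0,\dots,u^m=y$ with steps of length at most $\rho$ and $T(x,y)=\sum T(u^{i-1},u^i)$.

**Assumption 1 (Isotropy).** The law of $T$ is invariant under isometries of $\mathbb R^d$.

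**Assumption 2 (Rough bounds).** There is $\mu>0$ such that, for every $q<\infty$, we have $\sup_{|x|\le1}T(0,x)\in L^q$ and $\|T_s-\mu s\|_q\le C_qs^{2/3}$ for $s\ge1$.

**Assumption 3 (Locality).** There are variables $t_N(x,y)$, defined for $|x-y|\le\rho$ and determined by $\omega$ on $B(x,\rho^2)$, such that w.o.p. the following hold. We have $t_N(x,y)=T(x,y)$ for all such pairs with $|x|\le N^2$, and any two points of $B(0,N^2)$ are joined by a geodesic.

Appendix B shows that both examples satisfy these assumptions.

### 2.2 Constants and symbols

In the proofs we normalize $\mu=1$ and write
$$R(x,y)=T(x,y)-|x-y|,\qquad m(s)=\mathbb ET_s,\qquad x=(x_1,x^\perp).$$
We fix $\beta=1/(100d)$ and $p\ge300d^2$. Constants $C,c>0$ depend on the model and on $p$, and may change from line to line.

Two elementary facts are used repeatedly. If $|x-y|\le L$ and $u$ has distance $r\le L$ from the segment $[x,y]$, then
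$$|x-u|+|u-y|\ge|x-y|+cr^2/L. \tag{2.1}$$
A vector with component $s>0$ along a line and component $r$ orthogonal to it has length at most $s+r^2/(2s)$.

### 2.3 Main results

**Theorem 2.1.** *Let $d\ge2$ and let Assumptions 1–3 hold. There is $\varepsilon>0$ such that:*

1. **(Concentration)** *For all $q<\infty$ and $s\ge1$,*
$$\|T_s-\mu s\|_q\le C_q\,s^{1/2-\varepsilon}.$$
*In particular, $\operatorname{Var}T_s\le Cs^{1-2\varepsilon}$.*
2. **(Ratio convergence)** *For $s\ge1$, we have $\left|\frac{m(s)}{m(2s)}-\frac12\right|\le Cs^{-1/2-\varepsilon}$.*
3. **(Shape and wandering)** *Almost surely, $|T(0,x)-\mu|x||\le|x|^{1/2-\varepsilon}$ for all large $|x|$. W.o.p., every geodesic from $0$ to $Ne_1$ stays within distance $N^{3/4-\varepsilon/2}$ of the segment between these points.*

**Corollary 2.2.** *These conclusions hold in every dimension $d\ge2$ for the Howard–Newman model with any $\alpha>1$, and for the Riemannian models above.*

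### 2.4 Outlook

The value of $\varepsilon$ produced by the proof is extremely small, whereas the planar prediction is $\chi=1/3$. We use that the limit shape is a ball, so we obtain nothing for $\mathbb Z^d$. We expect the assumptions to hold for supercritical random geometric graphs, but do not verify this here.

## 3 Uniform estimates

### 3.1 Gauges and regular configurations

Fix $C_0\ge1$ with $\|R(0,se_1)\|_p\le C_0s^{2/3}$ for $s\ge1$. For $\chi\in[1/3,1/2)$, a *$\chi$-gauge* is a function $Q$ on $[1,\infty)$ such that $Q(s)/s^\chi$ is non-decreasing, $Q(s)/s^{2/3}$ is non-increasing, and
$$\max\{s^\chi,\ \|R(0,se_1)\|_p\}\le Q(s)\le C_0s^{2/3}.$$
We put $W(s)=\sqrt{sQ(s)}\le Cs^{5/6}$. From now on $Q$ is a $\chi$-gauge. **All constants and thresholds are uniform in $\chi$ and $Q$.**

Call $\omega$ *regular*, and denote this event by $\mathcal A_N$, if the properties in Assumption 3 hold and $|R(x,y)|\le N^{0.7}$ for all $x,y\in B(0,100dN)$. By Assumption 2 and a union bound over a unit grid, $\mathcal A_N$ holds w.o.p. The moments of $\sup T$ on this ball grow polynomially in $N$. Hence $\mathcal A_N^c$ contributes less than any negative power of $N$ to the expectations below.

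Passage times add along geodesics. So, on $\mathcal A_N$ and for endpoints in $B(0,50dN)$:

* **(R1)** A geodesic stays within $CN^{0.85}$ of the segment between its endpoints, by (2.1).
* **(R2)** Along a geodesic from $z$ to $z+Ne_1$, the first coordinate never falls more than $2N^{0.7}$ below an earlier value.

For $U\subset B(0,N^2)$, let $T_U(x,y)$ be the infimum of $\sum t_N(u^{i-1},u^i)$ over sequences in $U$ from $x$ to $y$ with steps at most $\rho$. It is determined by $\omega$ on the $\rho^2$-neighbourhood of $U$. On $\mathcal A_N$ we have $T_U(x,y)\ge T(x,y)$, with equality if a geodesic lies in $U$.

### 3.2 Bounds

Let $Z(o,n)$ be the smallest number such that, for all $x,y\in o+[-5n,5n]^d$,
$$|R(x,y)|\le Z(o,n)\,Q(n)\Big(\frac{|x-y|}n+n^{-1/3}\Big)^{1/5}\Big(1+\frac{|x^\perp-o^\perp|+|y^\perp-o^\perp|}{W(n)}\Big)^{\beta}. \tag{3.1}$$

**Lemma 3.1.** *For large $n$ we have $\|Z(o,n)\|_p\le C$.*

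*Proof.* Take $o=0$, and write $Q=Q(n)$, $W=W(n)$. Fix a dyadic $K$ with $1\le K\le Cn/W$, and let $B=[-5n,5n]\times[-KW,KW]^{d-1}$. For dyadic $\tau\in[n^{-4/5}/2,C]$ define the nested grids
$$\mathcal G_\tau=100B\cap c\tau^2\big(K^{-1}n\mathbb Z\times W\mathbb Z^{d-1}\big).$$
Let $H_\tau$ be the maximum of $|R(a,b)|$ over $a,b\in\mathcal G_\tau$ with $|a-b|\le10\tau n$. The grid has at most $C(K/\tau^2)^d$ points, so
$$\|H_\tau\|_p\le C(K/\tau^2)^{2d/p}\tau^{1/3}Q\le CK^{2d/p}\tau^{1/4}Q .$$
Let $H_*$ be the supremum of $T(a,b)+|a-b|$ over $a,b\in100B$ with $|a-b|\le4n^{1/5}$. The $T$-diameter of a unit cube has all moments, so $\|H_*\|_p\le Cn^{1/4}\le Cn^{-1/12}Q$.

Consider the line through two points of $10B$ at distance at least $\tau n$. Its direction has transversal component at most $CKW/(\tau n)$. If $c$ is small, rounding a point of this line in $10B$ to $\mathcal G_\tau$ therefore moves it by at most $\tau n/100$, and leaves it within $C\tau W$ of the line. A link of length comparable to $\tau n$ between such rounded points exceeds its projection on the line by at most $C(\tau W)^2/(\tau n)=C\tau Q$.

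Pairs at distance at most $4n^{1/5}$ are controlled by $H_*$. Otherwise let $x,y\in10B$ and $\tau n\le|x-y|<2\tau n$. Take the points of $[x,y]$ at distance $2^{-j}|x-y|$ from either endpoint, for all $j\ge1$ for which this distance is at least $n^{1/5}$. Round them to $\mathcal G_{2^{-j}\tau}$. The projections of the links telescope, so the triangle inequality gives
$$R(x,y)\le C\sum_{\tau'\le\tau}(H_{\tau'}+\tau'Q)+2H_*. \tag{3.2}$$

For a lower bound let $x,y\in B$, and round $2x-y$ and $2y-x$ to points $a,b\in\mathcal G_\tau$. Then $|a-x|+|x-y|+|y-b|\le|a-b|+C\tau Q$. Hence
$$R(x,y)\ge R(a,b)-R(a,x)-R(y,b)-C\tau Q,$$
and the right side is controlled by $H_\tau$ and (3.2).

Thus, for $\tau\ge n^{-1/3}$, the supremum of $|R(x,y)|$ over $x,y\in B$ with $|x-y|\le\tau n$ has $L^p$ norm at most $CK^{2d/p}\tau^{1/4}Q$. Divide by $K^\beta\tau^{1/5}Q$ and sum over dyadic $K$ and $\tau$. The sum is bounded because $\beta p\ge3d$. ∎

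Now let $N^{9/10}\le n\le N$ and $|o|\le2N$. Define $\hat Z(o,n)$ as in (3.1), with $T_U$ in place of $T$ for $U=o+[-6n,6n]^d$, and truncate it at $N$. By (R1), $\hat Z=Z$ on $\mathcal A_N$. So $\|\hat Z\|_p\le C$, and $\hat Z$ is determined by $\omega$ on $o+[-7n,7n]^d$.

### 3.3 Localization and continuity

**Lemma 3.2 (Localization).** *Let $n,o$ be as above and $S\ge1$. Let $x,y\in o+[-4n,4n]^d$ have transversal distance at most $SW(n)$ from $o$. On $\mathcal A_N$, every geodesic from $x$ to $y$ stays within distance $C(1+Z(o,n))S^\beta W(n)$ of $[x,y]$.*

*Proof.* Let a point of the geodesic have distance $rW(n)$ from $[x,y]$. By (R1) it lies in $o+[-5n,5n]^d$. Then (2.1) and (3.1) give $r^2\le CZ(o,n)(S+r)^\beta$, which implies the claim. ∎

For $\delta\in(0,1)$ let $D_\delta=\{x:|x_1|\le\delta Q(N),\ |x^\perp|\le\delta W(N)\}$ and
$$\operatorname{osc}_\delta=\sup\{T(x',y')-T(x,y):x,x'\in D_\delta,\ y,y'\in Ne_1+D_\delta\}.$$

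**Lemma 3.3 (Continuity).** *For $N\ge N_0(\delta)$ we have $\|\operatorname{osc}_\delta\|_{p/2}\le C\delta^{1/10}Q(N)$.*

*Proof.* Work on $\mathcal A_N$, and put $Z=Z(0,N)$ and $\tau=\sqrt\delta/10$. On a geodesic from $x$ to $y$, let $u$ be the first point with $u_1\ge\tau N$ and $v$ the last with $v_1\le(1-\tau)N$. Then
$$T(x',y')-T(x,y)\le[T(x',u)-T(x,u)]+[T(v,y')-T(v,y)].$$
Lemma 3.2 gives $|u^\perp|\le C(1+Z)W(N)$, so $|x'-u|-|x-u|\le C(1+Z)\delta Q(N)/\tau$. By (3.1), both $|R(x,u)|$ and $|R(x',u)|$ are at most $C(1+Z)^2\tau^{1/5}Q(N)$. The second bracket is treated in the same way. Hence $\operatorname{osc}_\delta\le C(1+Z)^2\delta^{1/10}Q(N)$, and Lemma 3.1 applies. ∎

### 3.4 Gaining a moment

**Lemma 3.4.** *For all $N\ge1$ we have $\|T_N-N\|_{p+1}\le CQ(N)$.*

*Proof.* We show that $\mathbb P(|T_N-N|>tQ(N))\le Ct^{-p-2}$. If $t\ge N^{2/5}$, then $tQ(N)\ge t^{1/6}N^{2/3}$ and Assumption 2 suffices. So let $t\le N^{2/5}$ be large, and put
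$$M=\lfloor t^{1/4}\rfloor,\qquad n=N/M\ge N^{9/10},\qquad S=\sum_{k=0}^{M-1}\big(1+\hat Z(kne_1,n)\big).$$
We may work on $\mathcal A_N$. The triangle inequality gives $T_N-N\le CSQ(n)$.

For the lower bound, cut a geodesic at the first points where its first coordinate reaches $n,2n,\dots,(M-1)n$. Let $HW(n)$ be the largest distance of these points from the axis. By (2.1) and (3.1),
$$T_N-N\ge\big(cH^2/M-C(1+H)^\beta S\big)Q(n)\ge-C(MS)^\beta S\,Q(n).$$
The last step holds because the bracket is positive for $H\ge CMS$.

Since $Q(n)\le M^{-1/3}Q(N)$, the event $|T_N-N|>tQ(N)$ forces $S>z:=ct^{1.07}$. Then either one term of $S$ exceeds $z/40$, or more than $20$ terms exceed $z/(2M)$. In the second case two of these terms have indices differing by at least $20$, and such terms are independent. The probability is therefore at most
$$CMz^{-p}+CM^2(z/M)^{-2p}\le Ct^{-p-2}.\qquad∎$$

## 4 Concentration of measure

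The following proposition is the core of the paper. It says that, for $\chi$ close to $1/2$, the fluctuations are much smaller than any gauge.

**Proposition 4.1.** *For every $\eta>0$ there are $\chi\in[1/3,1/2)$ and $N_0$ such that every $\chi$-gauge satisfies*
$$\|T_N-m(N)\|_p\le\eta\,Q(N),\qquad N\ge N_0 .$$

*Proof.* We choose, in this order, a large integer $h$, a small $\tau>0$, and large integers $\ell$ and $M$. Constants $C$ do not depend on them, and $N$ is large in terms of all of them. Put $n=N/M$, $Q=Q(n)$ and $W=W(n)$.

**Step 1: Cells and labels.** *Slab $k$* is the set $[kn,(k+1)n)\times\mathbb R^{d-1}$. We cut it into *cells* whose cross-sections are the cubes of the grid $h^4W\mathbb Z^{d-1}$. Let $\mathcal I$ be the family of the at most $CN^d$ cells that meet $B(0,3N)$. For $I\in\mathcal I$, let $\omega_I$ be the restriction of $\omega$ to $I$, and let $I^\circ$ be the set of points at distance more than $\rho^2$ from the complement of $I$.

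If $I$ lies in slab $k$, its *entries* and *exits* are the points of $I^\circ$ in
$$\{(k+2\tau)n\}\times\tau W\mathbb Z^{d-1}\quad\text{and}\quad\{(k+1-2\tau)n\}\times\tau W\mathbb Z^{d-1},$$
respectively. The *profile* of $I$ is the list of the numbers
$$\Big\lfloor\frac{T_{I^\circ}(a,b)-|a-b|}{\tau Q}\Big\rfloor,\qquad a\text{ an entry},\ b\text{ an exit},$$
where values that are infinite or exceed $\tau^{-2}$ in modulus are replaced by a symbol $*$. The profile is determined by $\omega_I$. It takes at most $J=J(h,\tau)$ values, *independently of $N$*.

The *label* of $I$ is its profile, except that values of probability less than $\pi:=\tau^p/J$ are replaced by a fixed most likely value. Every value of the label has probability at least $\pi$. Label and profile differ with probability at most $\tau^p$.

Independently over the cells, let $\omega_I^1$ be an independent copy of $\omega_I$, and let $\omega_I^2$ be a conditionally independent copy given the label. Call $I$ *mismatched* if $\omega_I$ and $\omega_I^2$ have different profiles. This has probability at most $2\tau^p$.

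A superscript $I,j$ indicates that $\omega_I$ is replaced by $\omega_I^j$. Each configuration $\omega^{I,j}$ has the law of $\omega$. So the event $\mathcal A$ that $\omega$ and all $\omega^{I,j}$ are regular holds w.o.p.

Let $L\in[M^{3/5},2M^{3/5}]$ be a multiple of $h^4$, let $\Lambda=\{0\}\times W\{0,\dots,L-1\}^{d-1}$, and define
$$F=\frac1{|\Lambda|}\sum_{z\in\Lambda}\min\{T_{B(0,2N)}(z,z+Ne_1),\,2N\}.$$
This is a bounded function of $(\omega_I)_{I\in\mathcal I}$. For regular configurations it is the average of the times $T(z,z+Ne_1)$. Hence, on $\mathcal A$,
$$(F^{I,j}-F)_+\le\frac1{|\Lambda|}\sum_zG_z^{I,j},\qquad G_z^{I,j}:=\big(T^{I,j}(z,z+Ne_1)-T(z,z+Ne_1)\big)_+ . \tag{4.1}$$

**Step 2: The skeleton of a geodesic.** For $o\in n\mathbb Z\times W\mathbb Z^{d-1}$ with $|o|\le2N$, put
$$Y(o)=1+\hat Z(o,n)+\max_I\frac{\hat Z^{I,1}(o,n)+\hat Z^{I,2}(o,n)+\tau^{-1}\mathbf 1\{I\text{ mismatched}\}}{(1+\operatorname{dist}(o^\perp,I^\perp)/W)^\beta}.$$
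The maximum runs over the cells of $\mathcal I$ within distance $2n$ of the hyperplane $\{x_1=o_1\}$, and $I^\perp$ is the cross-section of $I$. For $|o|>2N$ put $Y(o)=1$.

Bounding the maximum of $p$-th powers by their sum and using $\beta p\ge3d$ gives $\|Y(o)\|_p\le C$. The variables $Y(kn,\cdot)$ depend only on the slabs $k-8,\dots,k+8$, so Lemma A.1 applies to them.

For $z\in\Lambda$ let $\gamma^z$ be a geodesic from $z$ to $z+Ne_1$, when one exists. We select it by one measurable rule applied to $T(z+\cdot,z+\cdot)$, so that $\gamma^z$ has the law of $z+\gamma^0$.

Fix $z$, write $\gamma=\gamma^z$, and work on $\mathcal A$. For $0<k<M$ let $\gamma_k$ be the first point of $\gamma$ whose first coordinate is at least $kn$. Put $\gamma_k=z$ for $k\le0$ and $\gamma_k=z+Ne_1$ for $k\ge M$. For $0\le k\le M$ let $o_k$ be a nearest point to $\gamma_k$ in $\{kn\}\times W\mathbb Z^{d-1}$, and put $o_{-1}=o_0$. Define
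$$Y_k=Y(o_k),\qquad D_k=|\gamma_k^\perp-\gamma_{k-1}^\perp|/W,\qquad S_k=1+D_k+D_{k+1}+D_{k+2}.$$
With $q=8(d+2)$, we claim that
$$\mathbb E\Big[\mathbf 1_{\mathcal A}\sum_{k=-1}^M(S_k^2+Y_k^q)\Big]\le CM. \tag{4.2}$$

By (3.1), for $1\le k\le M$,
$$T(\gamma_{k-1},\gamma_k)\ge(\gamma_k-\gamma_{k-1})\cdot e_1+cD_k^2Q-CY_{k-1}(1+D_k)^\beta Q.$$
Summing over $k$ and using Young's inequality gives
$$\sum D_k^2\le\frac CQ\big(T(z,z+Ne_1)-N\big)_++C\sum Y_k^2 .$$
The first term has expectation at most $CQ(N)/Q\le CM$. Lemma A.1 gives
$$\sum Y_k^q\le C\sum(1+D_k)+\Xi,\qquad\mathbb E\Xi\le CM.$$
We insert this into the previous bound and absorb $\sum D_k$ into $\sum D_k^2$. This proves (4.2).

**Step 3: Resampling one cell.** Say that $\gamma$ *visits* a set if it comes within distance $2\rho^2$ of it. By (R2), $\gamma$ visits only the slabs $-1,\dots,M$, and it visits slab $k$ only between $\gamma_{k-1}$ and $\gamma_{k+2}$.

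By Lemma 3.2, this part of $\gamma$ lies within $CY_kS_k^\beta W$ of the segment $[\gamma_{k-1},\gamma_{k+2}]$. It therefore has transversal distance at most $CY_kS_kW$ from $o_k$, and it visits at most $CS_k(Y_kS_k^\beta)^{d-1}$ cells of slab $k$.

If $\gamma$ does not visit $I$, then $G_z^{I,j}=0$ by locality. Otherwise let $x$ and $y$ be its first and last points within $2\rho^2$ of $I$. The steps before $x$ and after $y$ keep their cost, so
$$G_z^{I,j}\le\big(T^{I,j}(x,y)-T(x,y)\big)_+ . \tag{4.3}$$
By (3.1) and the definition of $Y$, this is at most $CY_k(Y_kS_k)^{2\beta}Q$. Consequently, for $j=1,2$,
$$\sum_{I\subset\text{slab }k}(G_z^{I,j})^2\le CQ^2U_k,\qquad U_k:=S_k^{3/2}Y_k^{d+2}. \tag{4.4}$$
Young's inequality gives $U_k^{8/7}\le S_k^2+Y_k^q$.

**Step 4: The variance given the labels.** Call slab $k$ *good* for $\gamma$ if

* $1\le k\le M-2$,
* $Y_k\le h$ and $S_k\le h$, and
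* $o_k^\perp$ has distance at least $h^3W$ from the boundaries of all cross-sections.

Otherwise call it *bad*. By (4.2), the second condition fails for at most $CM/h$ slabs in expectation. Since $\gamma^z$ has the law of $z+\gamma^0$ and $h^4$ divides $L$, the third fails with probability at most $C/h$ on average over $z\in\Lambda$. So the expected number of bad slabs, averaged over $z$, is at most $CM/h$.

Let slab $k$ be good. Near this slab, $\gamma$ has transversal distance at most $Ch^2W$ from $o_k$. It thus visits only the cell $I$ of slab $k$ whose cross-section contains $o_k^\perp$. This cell is not mismatched, because $Y_k\le h<1/\tau$. We claim that
$$G_z^{I,2}\le Ch^2\tau^{1/5}Q. \tag{4.5}$$

The points $x,y$ of (4.3) lie within $2\rho^2$ of the left and right face of $I$, respectively. Let $u$ be the first point of $\gamma$ with $u_1\ge(k+4\tau)n$, and $v$ the last with $v_1\le(k+1-4\tau)n$. The points $x,u,v,y$ occur along $\gamma$ in this order.

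Choose an entry $a$ within $C\tau W$ of the point where $[x,u]$ crosses the hyperplane of entries. Choose an exit $b$ in the same way for $[v,y]$. Then
$$|x-a|+|a-u|\le|x-u|+C\tau Q,\qquad|v-b|+|b-y|\le|v-y|+C\tau Q.$$
All six of these distances are at most $C\tau n$. By (3.1), the corresponding values of $|R|$ and $|R^{I,2}|$ are at most $Ch^2\tau^{1/5}Q$.

By Lemma 3.2, a geodesic from $a$ to $b$ lies in $I^\circ$, so $T_{I^\circ}(a,b)=T(a,b)$. Moreover $|R(a,b)|\le Ch^2Q$, so the profile does not show $*$ at $(a,b)$ when $\tau$ is small. The two profiles agree, and therefore
$$T^{I,2}(a,b)\le T^{I,2}_{I^\circ}(a,b)\le T(a,b)+\tau Q.$$
It follows that
$$\begin{aligned}T^{I,2}(x,y)&\le\big[T^{I,2}(x,a)+T(a,u)\big]+T(u,v)+\big[T(v,b)+T^{I,2}(b,y)\big]+\tau Q\\&\le T(x,u)+T(u,v)+T(v,y)+Ch^2\tau^{1/5}Q\\&=T(x,y)+Ch^2\tau^{1/5}Q .\end{aligned}$$
This proves (4.5).

Given the labels, the $\omega_I$ remain independent. The Efron–Stein inequality then gives
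$$\mathbb E\operatorname{Var}(F\mid\text{labels})\le\sum_I\mathbb E(F^{I,2}-F)_+^2 .$$
We insert (4.1) and use Jensen's inequality in $z$. On good slabs we apply (4.5). On bad slabs we apply (4.4), Hölder's inequality with exponents $8$ and $8/7$, and (4.2). The result is
$$\mathbb E\operatorname{Var}(F\mid\text{labels})\le CMQ^2\big(h^4\tau^{2/5}+h^{-1/8}\big). \tag{4.6}$$

**Step 5: The variance due to the labels.** Let $f=\mathbb E[F\mid\text{labels}]$. In the notation of Lemma A.2, $\partial_If=\mathbb E[F-F^{I,1}\mid\text{labels}]$. The law of $F-F^{I,1}$ is symmetric, so
$$\|\partial_If\|_r\le2\|(F^{I,1}-F)_+\|_r,\qquad r\ge1.$$
Put $g_I=|\Lambda|^{-1}\sum_z\mathbb E[\mathbf 1_{\mathcal A}(G_z^{I,1})^2]$. By (4.2) and (4.4), $\sum_Ig_I\le CMQ^2$. Hence $\sum_I\|\partial_If\|_2^2\le CMQ^2$.

Let $p_I$ be the average over $z$ of $\mathbb P(\mathcal A,\ \gamma^z\text{ visits }I)$, and let $I$ lie in slab $k$. By Step 3, on $\mathcal A$ the geodesic $\gamma^0$ visits $I-z$ for at most a fraction $C(h^4+Y_kS_k)/L$ of the shifts $z\in\Lambda$. By (4.2) and the Cauchy–Schwarz inequality, $\mathbb E[\mathbf 1_{\mathcal A}Y_kS_k]\le CM^{1/2+1/32}$. Thus $p_I\le CM^{-1/15}$ once $M\ge h^8$.

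Since $G_z^{I,1}$ vanishes unless $\gamma^z$ visits $I$, Hölder's inequality gives
$$\Big\|\mathbf 1_{\mathcal A}\frac1{|\Lambda|}\sum_zG_z^{I,1}\Big\|_{3/2}^2\le p_I^{1/3}g_I.$$
Lemma A.2 now yields, with $\Theta$ depending only on $\pi$,
$$\operatorname{Var}f\le CMQ^2\big(\Theta^\ell M^{-1/45}+\ell^{-1}\big). \tag{4.7}$$

**Step 6: Conclusion.** Let $\theta>0$. By (4.6) and (4.7), successive choices of $h,\tau,\ell$ give $\operatorname{Var}F\le\theta^2MQ^2$ for all large $M$.

Since $W(N)\ge M^{2/3}W$, every $z\in\Lambda$ satisfies $|z|\le CM^{-1/15}W(N)$. Lemma 3.3 then gives $\|F-T_N\|_1\le CM^{-1/150}Q(N)$. We fix $M\ge64$ so large that this is at most $\theta Q(N)$.

None of these choices depends on $\chi$. We now set $\chi=\frac12-\frac1{\log_2M}$, so that
$$\sqrt M\,Q\le M^{1/2-\chi}Q(N)=2Q(N).$$
Therefore $\|T_N-m(N)\|_1\le2\|F-T_N\|_1+\sqrt{\operatorname{Var}F}\le4\theta Q(N)$. Interpolation with Lemma 3.4 gives $\|T_N-m(N)\|_p\le C\theta^{1/p^2}Q(N)$. Taking $\theta$ small completes the proof. ∎

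## 5 Near superadditivity and ratio convergence

### 5.1 Near superadditivity

We follow the covering argument of [15, 9]. There the entire sphere is covered, which costs a logarithm. Lemmas 3.2 and 3.3 let us use a number of points that does not grow with $N$.

**Proposition 5.1.** *For every $\kappa>0$ there are $\eta>0$ and $N_1$, independent of $\chi$ and $Q$, with the following property. If $N\ge N_1$ and $\|T_N-m(N)\|_p\le\eta Q(N)$, then*
$$0\le2m(N)-m(2N)\le\kappa\,Q(N).$$

*Proof.* The left inequality follows from the triangle inequality. For the right one, write $Q=Q(N)$, $W=W(N)$ and $X=2m(N)-T_{2N}$. We have $\|X\|_2\le CQ$.

Take a geodesic from $0$ to $2Ne_1$. Let $x$ be its last point before it first leaves the open ball $B(0,N)$. Let $y$ be its last point outside the open ball $B(2Ne_1,N)$. The balls are disjoint, so
$$T_{2N}\ge T(0,x)+T(y,2Ne_1).$$
Both $x$ and $y$ are within $\rho$ of the respective spheres.

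Fix $K\ge1$ and $\delta\in(0,1)$. By Lemma 3.2, outside an event of probability $CK^{-2}$ the geodesic stays within $KW$ of the segment. Cover $\partial B(0,N)\cap B(Ne_1,2KW)$ by at most $C(K/\delta)^{d-1}$ balls of radius $\delta W/2$, with centres $w$ on the sphere.

For one of these centres, $x$ lies in the image of $Ne_1+D_\delta$ under a rotation that sends $Ne_1$ to $w$. Indeed, the offset of $x$ in the direction of $w$ is at most $\delta^2Q/8+\rho\le\delta Q$. Let $\operatorname{osc}_\delta^w$ denote the rotated oscillation. Then
$$T(0,x)\ge m(N)-\max_w\big(|T(0,w)-m(N)|+\operatorname{osc}_\delta^w\big).$$
The reflected bound holds for $T(y,2Ne_1)$. We estimate the maxima in $L^{p/2}$, using isotropy and Lemma 3.3, and use the Cauchy–Schwarz inequality on the exceptional event. This gives
$$\mathbb EX\le CQ\Big(K^{-1}+(K/\delta)^{2d/p}\big(\delta^{1/10}+\eta\big)\Big).$$
Since $2d/p<1/10$, it suffices to choose $K$ large, then $\delta$ small, then $\eta$ small. ∎

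### 5.2 Convergence rates

*Proof of Theorem 2.1.* Let $p=300d^2$. Take $\eta\le1/10$ from Proposition 5.1 for $\kappa=1/10$. Then take $\chi<1/2$ from Proposition 4.1 for this $\eta$. Define
$$Q(s)=\sup_{t\ge1}\ \max\{t^\chi,\|T_t-t\|_p\}\cdot\min\{(s/t)^\chi,(s/t)^{2/3}\}. \tag{5.1}$$
Each function of $s$ under the supremum has the two required monotonicity properties and is at most $C_0s^{2/3}$. So $Q$ is a $\chi$-gauge, and both propositions apply for $N\ge N_2:=\max\{N_0,N_1\}$.

Since $m(s)/s\to1$, summing over dyadic scales gives, for $N\ge N_2$,
$$0\le m(N)-N=\sum_{j\ge0}\frac{2m(2^jN)-m(2^{j+1}N)}{2^{j+1}}\le\frac{Q(N)}{10}\sum_{j\ge0}2^{-j/3-1}\le\frac3{10}Q(N).$$
Together with Proposition 4.1 this yields
$$\|T_N-N\|_p\le\tfrac12Q(N),\qquad N\ge N_2. \tag{5.2}$$

We insert (5.2) into (5.1). The monotonicity properties imply $Q(t)\min\{(s/t)^\chi,(s/t)^{2/3}\}\le Q(s)$. So the terms $\|T_t-t\|_p$ with $t\ge N_2$ contribute at most $Q(s)/2$. All other terms contribute at most $C_0N_2s^\chi$. Since $Q(s)$ is finite, we conclude that $Q(s)\le C_0N_2s^\chi$.

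By Lemma 3.4, a constant multiple of $s^\chi$ is then a $\chi$-gauge with $p+1$ in place of $p$ and a larger $C_0$. Iterating gives $\|T_s-s\|_q\le C_qs^\chi$ for every $q$. This proves items 1 and 2 for any $\varepsilon<1/2-\chi$.

Finally, choose $\chi<\chi'<1/2-\varepsilon$. A union bound over a unit grid shows that w.o.p. $|R(x,y)|\le N^{\chi'}$ for all $x,y\in B(0,100dN)$. The Borel–Cantelli lemma along $N=2^j$ gives the first part of item 3. By (2.1), geodesics from $0$ to $Ne_1$ stay within $CN^{(1+\chi')/2}$ of the segment, which gives the second part. ∎

## Appendix A: Auxiliary inequalities

**Lemma A.1.** *Let $Y(k,j)\ge1$, for $0\le k\le M$ and $j\in\mathbb Z^{d-1}$, satisfy $\|Y(k,j)\|_p\le C$. Suppose that the families $Y(k,\cdot)$ are independent as $k$ runs through any residue class modulo $20$. Fix $j_0$ and $1\le q\le p/(2d)$. There is $\Xi\ge0$ with $\mathbb E\Xi\le CM$ such that all sequences $j_0,\dots,j_M$ satisfy*
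$$\sum_kY(k,j_k)^q\le CV+\Xi,\qquad V:=\sum_k|j_k-j_{k-1}|_\infty .$$

*Proof.* Take $j_0=0$. Fix an integer $i\ge0$ and put $w=4^i$. We attach to $(j_k)$ a coarse sequence $a_k\in w\mathbb Z^{d-1}$ with $a_0=0$. We keep $a_k=a_{k-1}$ if $|j_k-a_{k-1}|_\infty\le2w$, and otherwise let $a_k$ be a grid point nearest to $j_k$. Between successive changes of $a$, the sequence $j$ moves by at least $w$. Hence $V(a):=\sum|a_k-a_{k-1}|_\infty\le2V$.

For a deterministic coarse sequence $a$, let $n(a)$ count the indices $k$ such that $Y(k,j)^q>2^i$ for some $j$ with $|j-a_k|_\infty\le2w$. Each index is counted with probability at most $Cw^{d-1}2^{-ip/q}\le C4^{-i}$. Hölder's inequality over the residue classes gives $\mathbb Ee^{n(a)}\le\exp(C4^{-i}M)$. Also,
$$\sum_ae^{-(i+1)V(a)/w}\le\exp(Ce^{-i}M).$$
By Jensen's inequality, the non-negative variable $\Xi_i=\sup_a\big(n(a)-(i+1)V(a)/w\big)$ satisfies $\mathbb E\Xi_i\le Ce^{-i}M$. Therefore
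$$\#\{k:Y(k,j_k)^q>2^i\}\le2(i+1)4^{-i}V+\Xi_i.$$
Since $Y^q\le1+\sum_{i\ge0}2^i\mathbf 1\{Y^q>2^i\}$, the lemma holds with $\Xi=M+1+\sum_i2^i\Xi_i$. ∎

The next lemma is a standard form of Talagrand's inequality [19].

**Lemma A.2.** *Let $f$ be a function of finitely many independent variables, each of whose values has probability at least $\pi>0$. Let $\partial_If=f-\mathbb E_If$, where $\mathbb E_I$ averages over the variable with index $I$. There is $\Theta=\Theta(\pi)$ such that, for all integers $\ell\ge1$,*
$$\operatorname{Var}f\le\Theta^\ell\sum_I\|\partial_If\|_{3/2}^2+\frac1\ell\sum_I\|\partial_If\|_2^2 .$$

*Proof.* Write the orthogonal decomposition $f=\sum_Sf_S$, so that $\partial_If=\sum_{S\ni I}f_S$. The terms with $|S|>\ell$ contribute at most $\ell^{-1}\sum_I\|\partial_If\|_2^2$ to the variance. The others contribute at most $\sum_I\|(\partial_If)^{\le\ell}\|_2^2$, where $g^{\le\ell}$ is the part of $g$ of degree at most $\ell$.

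Hypercontractivity on finite product spaces [18, Theorem 10.21] states that $\|g^{\le\ell}\|_3\le\Theta^{\ell/2}\|g^{\le\ell}\|_2$. Combined with $\|g^{\le\ell}\|_2^2\le\|g\|_{3/2}\|g^{\le\ell}\|_3$, this gives $\|g^{\le\ell}\|_2^2\le\Theta^\ell\|g\|_{3/2}^2$. ∎

## Appendix B: Verification of the assumptions

Assumption 1 is immediate in both examples.

**The Howard–Newman model.** For $|x|\le1$ we have $T(0,x)\le(2+2|q(0)|)^\alpha$, which has all moments. Hence $\|T_s\|_q\le C_qs$ for $s\ge1$. By [14] and [15, Theorem 2.2], there are $\mu,\kappa>0$ with
$$\mathbb P(|T_s-\mu s|\ge s^{2/3})\le C\exp(-cs^\kappa).$$
These bounds give Assumption 2.

Minimizing paths exist almost surely [15]. W.o.p., every ball of radius $c\rho$ centred in $B(0,N^3)$ contains a Poisson point. For small $c=c(\alpha)$, a hop longer than $\rho$ that starts in $B(0,N^3/2)$ can then be made cheaper by stopping near the point at distance $\rho/2$ along it. By Assumption 2, minimizing paths between points of $B(0,N^2)$ stay in $B(0,N^3/2)$ w.o.p. After adding the endpoints $x$ and $y$, they are geodesics in our sense.

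Let $t_N(x,y)$ be the passage time computed from the Poisson points in $B(x,\rho^2)$. By Assumption 2 and a union bound, w.o.p. all $|x|\le N^2$ satisfy $T(x,y)\le C\rho$ for $|x-y|\le\rho$, and $T(x,u)\ge c\rho^2$ for $\rho^2/2\le|x-u|\le\rho^2$. The minimizing path from $x$ to $y$ then stays in $B(x,\rho^2)$, so $t_N(x,y)=T(x,y)$.

**Riemannian models.** Minimizing curves exist and have Euclidean length at most $(b/a)|x-y|$. So Assumption 3 holds with $t_N=T$ for large $N$.

For Assumption 2 we use Kesten's martingale inequality [16], in the form given in [9, Appendix B]. Suppose that martingale increments satisfy $|\Delta_k|\le C$ and $\mathbb E[\Delta_k^2\mid\mathcal F_{k-1}]\le\mathbb E[U_k\mid\mathcal F_{k-1}]$, where $U_k\ge0$ and $\sum U_k\le Cs$. Then $\sum\Delta_k/\sqrt s$ has exponential tails, uniformly in $s\ge1$.

We reveal $\omega$ one unit cube at a time. Resampling a cube increases $T_s$ by at most a constant, and only if a chosen minimizing curve comes within distance $1$ of it. We may therefore take $U_k$ to be a constant times the indicator of this event. This yields $\|T_s-m(s)\|_q\le C_q\sqrt s$ for all $q$.

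Covering $\partial B(0,s)$ and $\partial B(2se_1,s)$ by $Cs^{d-1}$ unit balls now gives $m(2s)\ge2m(s)-Cs^{0.6}$. By subadditivity, $\mu=\lim m(s)/s\ge a$ exists. The dyadic sum of Section 5.2 then gives $0\le m(s)-\mu s\le Cs^{0.6}$. This proves Assumption 2, and with it Corollary 2.2.
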